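# Spherical space forms, infinite cyclic covers, and higher rank instantons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the finite groups that occur in the smooth orientable space form problem for $S^3\times\mathbb R$. A finite group is the torsion subgroup of the fundamental group of a closed orientable smooth 4-manifold with universal cover homotopy equivalent to $S^3$ if and only if it acts freely and orthogonally on $S^3$. This fails for topological manifolds. The proof counts instantons with structure groups $SU(n)$ and $Sp(2)$ on infinite cyclic covers. Applied to products with a circle, it determines the finite fundamental groups of closed 3-manifolds without Ricci flow.

## 1. Introduction

The spherical space form problem in dimension three asks which finite groups act freely on $S^3$. In 1957, Milnor [Mil57] reduced it to a list of groups that satisfy the evident necessary conditions but have no free orthogonal action. Lee [Lee73] removed part of this list. Surgery theory cannot remove the remaining groups $Q(8n,k,l)$, since some of them act freely on integral homology 3-spheres [Mad83, DM85]. They were excluded by Perelman's proof of elliptization; see [MT07].

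The corresponding problem in dimension four concerns cocompact actions on $S^3\times\mathbb R$. This problem and its higher-dimensional analogues have been studied by surgery theory; see, for example, [HM86, HP91] and [Hil02, Chapter 11]. Some of Milnor's groups do occur topologically. To our knowledge, it has remained open whether they occur smoothly. Elliptization does not decide this, because the quotient is not known to contain a cross-section with finite fundamental group. In this paper, we settle the question by gauge theory.

More precisely, let $X$ be a closed connected orientable 4-manifold. Its universal cover is homotopy equivalent to $S^3$ if and only if $\chi(X)=0$ and $\pi_1(X)\cong G\rtimes\mathbb Z$ with $G$ finite. In that case the universal cover is homeomorphic to $S^3\times\mathbb R$ [Hil02, Chapter 11]. The basic examples are the products $S^1\times(S^3/G)$.

**Theorem 1.1.** *Let $G$ be a finite group. There is a closed orientable smooth 4-manifold with Euler characteristic zero and fundamental group of the form $G\rtimes\mathbb Z$ if and only if $G$ acts freely and orthogonally on $S^3$.*

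No assumption is made on the smooth structure of the universal cover. Thus the two categories differ already in the groups that can act.

**Corollary 1.2.** *There is a finite group $G$ such that $G\times\mathbb Z$ acts freely, properly discontinuously and cocompactly on $S^3\times\mathbb R$ by orientation-preserving homeomorphisms, but has no such action by diffeomorphisms of any smooth structure.*

Taking products with a circle, we also obtain a new proof of the following consequence of Perelman's work.

**Corollary 1.3.** *Every finite fundamental group of a closed 3-manifold acts freely and orthogonally on $S^3$.*

Our interest in infinite cyclic covers comes from the work of Kang–Park–Taniguchi [KPT26] on $\widetilde H$-cobordisms. They observe that finite-dimensionality of the homology of an infinite cyclic cover forces twisted cohomology to vanish on high cyclic covers. Gauge theory equivariant under deck transformations then behaves as it would on a homology cobordism. In a similar spirit, we treat the universal cover $\widehat X$ as a cylinder, although we have no control over its cross-sections. Since free actions on homology spheres exist, we need equations that see the fundamental group. We therefore use instantons, in the periodic framework of Taubes [Tau87].

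An instanton of charge one on $\widehat X$ that is fixed by $H\le G$ has two limiting projective representations of $H$. Together they define a free orthogonal action on $S^3$. We find such fixed points in three steps.

First, the collar of concentrated instantons forces a nontrivial fixed locus for each subgroup of odd prime order. Second, adding a flat summand gives a moduli space of higher rank. This shows that a fixed locus contributes only if its limits satisfy a character identity, in which case it has a well-defined count $c$. Third, an $Sp(2)$ moduli space gives the relation
$$c^2=\pm c.$$
The first step gives information about $c$ at only one prime, and the third makes it a unit at every prime. Localization then produces fixed points for enough subgroups to exclude all of Milnor's groups.

Group actions on the charge one moduli space were used by Furuta [Fur89], Buchdahl–Kwasik–Schultz [BKS90] and Hambleton–Lee [HL92] to study actions on closed definite manifolds. Arguments with links of reducibles go back to Donaldson [Don83] and Fintushel–Stern [FS85]. For higher rank instanton invariants, see Kronheimer [Kro05], and for the periodic anti-self-duality index, see Ma [Ma21]. The new ingredients here are Proposition 3.4 and Theorem 4.1.

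Two questions remain.

**Question 1.4.** Is every manifold as in Theorem 1.1 finitely covered by one homeomorphic to $S^1\times(S^3/G)$, for a free orthogonal action of the same group $G$?

**Question 1.5.** Which finite groups occur when the action may reverse orientation?

### Notation

We write $C_n$ for a cyclic group of order $n$, and $V(g)$ for the character of a representation $V$. A representation and its flat bundle are denoted by the same letter. An *instanton* is an anti-self-dual connection of finite energy. Stabilizers of connections are taken modulo the center of the structure group.

## 2. Instantons on infinite cyclic covers

In this section, we establish an index formula and a compactness theorem on the covers of $X$. We then record the properties of virtual classes used later.

### 2.1. High cyclic covers and the index

Let $X$ be a closed oriented smooth 4-manifold with $\chi(X)=0$ and $\pi_1(X)=G\rtimes\mathbb Z$. The infinite cyclic cover $\widehat X/G$ contains a closed connected hypersurface separating its ends. After tubing it to boundaries of neighborhoods of circles, we may assume that its fundamental group surjects onto $G$. It embeds in all sufficiently high cyclic covers of $X$. Replacing $X$ by a suitable one, we may assume the following:

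- $\pi_1(X)=G\times\langle t\rangle$;
- there is a $G$-invariant smooth function $f\colon\widehat X\to\mathbb R$ with $f\circ t=f+1$, and $Y=f^{-1}(0)$ is a connected regular level set.

Fix a metric on $X$. For $H\le G$, set $N_H=\widehat X/H$, and write $X[a,b]=f^{-1}[a,b]\subset N_H$.

By [FQ90, Theorem 10.7A], $\widehat X/\langle t\rangle$ is homeomorphic to $S^1\times S^3$. Hence $H$ has cohomological period dividing four, $H^2(H;U(1))=0$, and $H^2_c(N_H;\mathbb Q)=0$. The class $[Y/H]$ generates $H_3(N_H)$, and therefore generates $H_3(H)$.

**Definition 2.1.** A *bundle with limits* is a Hermitian bundle $E\to N_H$ with a connection $A_0$ that agrees near $f=\pm\infty$ with the flat connections of representations $V_\pm$ of $H$. Its *charge* is $k(E)=-\int\operatorname{ch}_2(A_0)$.

Line bundles have charge zero. Pulling back to $\widehat X$ shows that $k(E)\in\frac1{|H|}\mathbb Z$. If $E$ has flat determinant, the Chern–Simons formula gives
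$$k(E)\equiv\pm\langle c_2(V_+)-c_2(V_-),[Y/H]\rangle \pmod{\mathbb Z},\tag{1}$$
where $H^4(H;\mathbb Z)=\operatorname{Hom}(H_3(H),\mathbb Q/\mathbb Z)$.

Let $L^2_{j,\delta}$ be the Sobolev space with weight a smoothing of $e^{\delta|f|}$, where $\delta>0$ is small. For $A\in A_0+L^2_{3,\delta}$, consider
$$\widehat L^2_{4,\delta}(E)\xrightarrow{d_A}L^2_{3,\delta}(\Lambda^1\otimes E)\xrightarrow{d_A^+}L^2_{2,\delta}(\Lambda^+\otimes E).\tag{2}$$
The hat means that we add sections that are $A_0$-parallel near infinity. Let $i(E)$ be the index of the sum of the second map and the adjoint of the first. When (2) is a complex, $i(E)=\dim H^1-\dim H^0-\dim H^2$. For real bundles we use real dimensions.

**Lemma 2.2.** *For the flat bundle of a representation $V$, the complex (2) has $H^0=V^H$ and $H^1=H^2=0$. Consequently, (2) is Fredholm for every bundle with limits.*

*Proof.* By taking invariants, it suffices to treat $H=1$ and $V=\mathbb C$. For every $z\in U(1)$, we have $H^2(\widehat X/\langle t\rangle;\mathbb C_z)=0$. Thus the twisted operators $d^+(d^+)^*$ are invertible, uniformly in $z$. By the Fourier transform along $\langle t\rangle$, the operator $d^+(d^+)^*$ on $\widehat X$ is invertible on unweighted Sobolev spaces. It remains so for small weights, and hence $H^2=0$.

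If $d^+a=0$, Stokes' theorem gives $da=0$, so $a=du$. The Poincaré inequality on the sets $X[l,l+2]$ shows that $u$ differs on each end from a constant by an element of $L^2_{4,\delta}$. Hence $H^1=0$. The last assertion follows by patching parametrices. ∎

**Lemma 2.3.** *There is a conjugation-invariant function $s\colon G\smallsetminus\{1\}\to\mathbb C$ such that, for every $H\le G$ and every bundle with limits $E\to N_H$ of rank $r$,*
$$i(E)=2k(E)-\frac r{|H|}+\frac1{2|H|}\sum_{1\ne g\in H}\Big((s(g)-1)V_+(g)-(s(g)+1)V_-(g)\Big).$$

*Proof.* The number $i(E)$ is the average of the character of the equivariant index on $\widehat X$. The pullback of $E$ is trivial near infinity, so it is obtained from a trivial bundle by a change in a ball. Excision and Lemma 2.2 show that the character at $1$ is $2|H|k(E)-r$.

Since $\Omega_3(BG)$ is finite, some number $n>0$ of copies of $Y$ bound a compact oriented free $G$-manifold $Z$. Set
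$$Z_+=Z\cup nX[0,\infty),\qquad Z_-=nX(-\infty,0]\cup(-Z),$$
using the halves of $\widehat X$. Let $n\eta_\pm$ be the characters of their untwisted $G$-equivariant indices.

Cut $n$ copies of $\widehat X$ at a level near each end, where the bundle is flat, and exchange the ends with halves of the double of $Z$. By excision, $n$ times the equivariant index of $E$ equals $n\eta_+V_++n\eta_-V_-$, up to indices on closed free $H$-manifolds. The characters of the latter vanish at $g\ne1$. Applying this to the trivial bundle gives $\eta_+(g)+\eta_-(g)=-1$. Now take $s=\eta_+-\eta_-$. ∎

### 2.2. Compactness

From now on, we use either $Sp(2)$ connections, or unitary connections with fixed flat determinant and gauge transformations of determinant one. Only finitely many structure groups will occur. We normalize energy to equal charge on instantons.

Choose an integer $m\ge3$ such that every loop in $X[-1,1]\subset\widehat X$ is null-homotopic in $X[1-m,m-1]$.

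**Lemma 2.4.** *There are $\epsilon,\delta',C>0$ with the following property. Let $a<b$ be integers or infinite. Suppose that $A$ is anti-self-dual on $X[a-m,b+m]\subset N_H$, with energy at most $2$, and that its energy $e_l$ on $X[l-m,l+m]$ is at most $\epsilon$ for $a\le l\le b$. Then, in some gauge on $X[a,b]$, we have $A=\Gamma+\alpha$, where $\Gamma$ comes from a representation of $H$ and*
$$\|\alpha\|_{C^4(X[l,l+1])}\le Ce^{-\delta'\min(l-a,\,b-l)}.$$

*Proof.* Put $\eta=\sqrt{e_l}$. On the balls of a fixed good cover, Uhlenbeck's theorem [Uhl82] and elliptic estimates give connection forms of size $O(\eta)$ in $C^6$. The transition functions are then within $O(\eta)$ of constants.

By the choice of $m$, any fixed loop in $X[l-1,l+1]$ that is trivial in $H$ has holonomy $1+O(\eta)$. Choosing a loop for each element of $H$ gives a map to the structure group that is multiplicative up to $O(\eta)$. Such a map is within $O(\eta)$ of a homomorphism [GKR74]. After normalization along a maximal tree in the nerve, the transition functions over $X[l-1,l+1]$ are within $O(\eta)$ of those of the resulting flat bundle. A partition of unity gives a gauge there with $\|\alpha\|_{C^5}\le C\eta$.

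For small $\epsilon$, the representations at consecutive integers are conjugate. By the Poincaré inequality, the change of gauge on their overlap is within $O(\sqrt{e_l}+\sqrt{e_{l+1}})$ of a parallel automorphism. Adjusting by these automorphisms and interpolating gives a single gauge.

Let $E(r)$ be the energy on $X[l-r,l+r]$. It is a difference of boundary Chern–Simons integrals, so it is at most $C(e_{l-r}+e_{l+r})$. Hence
$$E(r-m)\le C\big(E(r+m)-E(r-m)\big)$$
for $m\le r\le\min(l-a,b-l)$. Iterating gives exponential decay of $e_l$, and thus of $\alpha$. ∎

We take $\delta<\delta'$. Every instanton then belongs to one of our weighted spaces. In particular, abelian instantons are flat.

**Corollary 2.5.** *A sequence of instantons on $N_H$ of charge $0<k<1$ has a subsequence converging to a chain of translates of nonflat instantons, with matching limits and total charge $k$. If $k=1/|H|$, it has a subsequence converging in $L^2_{3,\delta}$ after translations and gauge transformations.*

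*Proof.* The number of integers with $e_l>\epsilon$ is bounded. Pass to a subsequence for which they form clusters of bounded diameter whose mutual distances diverge. Since $k<1$, there is no bubbling, so Uhlenbeck compactness gives a nonflat limit at each cluster. Lemma 2.4 controls the complement. When there is one cluster, patching its gauge to those on the ends gives weighted convergence. ∎

To remove translations, fix a smooth function $\psi\colon\mathbb R\to(0,1)$ with $\psi'<0$ and limits $1$ and $0$. For a nonflat connection and $0<\theta<1$, define $\zeta_\theta(A)$ by
$$\int\psi(f-\zeta_\theta(A))\,|F_A|^2=\theta\int|F_A|^2.$$
These functions are smooth. We call $\zeta=\zeta_{1/2}$ the *position*.

### 2.3. Virtual classes

We use the gauge group whose Lie algebra is the first space in (2) for the adjoint bundle. Connections framed at a base point, modulo this group, form a Hilbert manifold with a compact group action; see [Tau87, Section 7]. The anti-self-duality equation is an equivariant Fredholm section.

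Such a section with compact zero set has a *finite-dimensional model*. Add a finite-dimensional representation $F$ covering the cokernels. Near the zero set, the solutions of the enlarged equation form a manifold $\mathcal T$ with an equivariant map to $F$. The *virtual class* is dual to the pullback of the Thom class.

For a free action, this class is defined modulo $2$, and integrally if the determinant line is oriented. In the oriented case with finite stabilizers, it is defined rationally [CMS03]. It is invariant under homotopies with compact zero set and vanishes for boundaries. A regular isolated zero counts with its sign, divided by the order of its stabilizer.

**Lemma 2.6.** *If $H$ is cyclic of odd order, the determinant lines for $SU(n)$ and $Sp(2)$ on $N_H$ are orientable.*

*Proof.* The centralizers of the limits are connected, so it suffices to consider compactly supported gauge transformations. Their primary invariant lies in $H^3_c(N_H;\mathbb Z)\cong H$, which has odd order. An odd power of any of them is therefore homotopic to one supported in a ball.

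By excision, its effect on orientations can be computed on $S^4$. It is trivial for $SU(n)$ by [Don87]. For $Sp(2)$, the transformation comes from $\pi_4(Sp(1))$. The complement of $\mathfrak{sp}(1)$ in $\mathfrak{sp}(2)$ is the sum of a complex and a trivial representation, so the effect is again trivial. ∎

**Lemma 2.7.** *Suppose that a stratum has stabilizer $U(1)$, acting with weight one in the normal directions, and that the normal operator has complex index $n>0$. Let $[M]$ and $[\mathrm{Lk}]$ be the virtual classes of the stratum and its link. If $u$ restricts to a generator of $H^2$ on the projective fibers of the link, then*
$$\langle\alpha u^{n-1},[\mathrm{Lk}]\rangle=\pm\langle\alpha,[M]\rangle$$
*for every class $\alpha$ on the stratum of degree $\dim[M]$.*

*Proof.* In a finite-dimensional model, the link is a bundle with fiber $\mathbb{CP}^{n+r-1}$. Deform the invariant component of the equation to its pullback from the stratum, and the other component to zero. The zero set stays compact. The other component takes values in a bundle restricting to $\mathcal O(1)^r$ on each fiber. Integration along the fibers gives the formula. ∎

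**Lemma 2.8.** *Let $\ell$ be prime. Suppose that $C_\ell$ acts on a Fredholm section of index $d\ge0$ with compact zero set, preserving an orientation if $\ell$ is odd. Let $[M_j]$ be the virtual classes of the fixed components and $\mathcal N_j$ their normal index bundles. Then*
$$\sum_j\langle e(\mathcal N_j)^{-1},[M_j]\rangle$$
*equals the virtual count modulo $\ell$ if $d=0$, and vanishes if $d>0$. Here $e$ is the equivariant Euler class in localized Borel cohomology over $\mathbb F_\ell$.*

*Proof.* Apply the Borel localization formula [AP93] to the compactly supported pullback to $\mathcal T$ of the equivariant Thom class of $F$. Its integral lies in $H^{-d}(BC_\ell;\mathbb F_\ell)$. On a fixed component, the Thom class is that of $F^{C_\ell}$ times the Euler class of the complement of $F^{C_\ell}$. This gives the stated terms. ∎

## 3. Invariant instantons of charge one

We now describe the fixed loci in the charge one moduli space of $\widehat X$. We show that only those satisfying a character identity can contribute to Lemma 2.8. We then use the collar to find such a locus.

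### 3.1. Types and orthogonal actions

Let $\mathcal B$ be the space of gauge classes of $SU(2)$ connections of charge one on $\widehat X$. All are irreducible, because line bundles have charge zero. The group $G$ acts on $\mathcal B$.

A point fixed by $H$ determines a projective action of $H$ on the bundle. Since $H^2(H;U(1))=0$, this lifts to a unitary action, uniquely up to a character. We obtain a rank two bundle $E\to N_H$ of charge $1/|H|$, with flat determinant and limits $V_\pm$. Its *type* $\tau$ is the pair $(V_-,V_+)$, up to isomorphism and simultaneous twisting by a character.

Since $\det V_-=\det V_+$, left multiplication by $V_+$ and right multiplication by $V_-^{-1}$ define an orthogonal action of $H$ on $SU(2)=S^3$. Denote the corresponding real representation by $\mathbb R^4_\tau$.

**Lemma 3.1.** *This action on $S^3$ is free. If $H\neq1$, then $V_-$ and $V_+$ have no common summand.*

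*Proof.* If $g\ne1$ has a fixed point, the two limits are isomorphic on $\langle g\rangle$. By (1), the charge on $N_{\langle g\rangle}$ is an integer, whereas it equals $1/|\langle g\rangle|$. For the last assertion, two representations of rank two with equal determinants and a common summand are isomorphic. ∎

In particular, $V_+(g)\ne V_-(g)$ for $g\ne1$, so twisting by a nontrivial character changes the pair. The limits and the charge determine the bundle. Hence the fixed points of type $\tau$ form the connected configuration space $\mathcal B_\tau$ of $E$.

For $H\ne1$, the equations $F_A^+=0$ and $\zeta(A)=0$ have compact zero set in $\mathcal B_\tau$ by Corollary 2.5. We denote their virtual class by $[M_\tau]$. We use integral coefficients when $H$ is cyclic of odd order, and $\mathbb F_2$ otherwise.

**Definition 3.2.** A type is *linear* if
$$(s(g)-1)V_+(g)=(s(g)+1)V_-(g)\qquad\text{for all }1\ne g\in H.\tag{3}$$

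Linearity is preserved by restriction to subgroups and by conjugation in $G$.

**Lemma 3.3.** *Let $H\ne1$.*

1. *If $\tau$ is not linear, then $i(\operatorname{Hom}(J,E))>0$ for some irreducible representation $J$ of $H$.*
2. *If $\tau$ is linear, the $H$-equivariant index of $(F^+,\zeta)$ on $\mathcal B$ at a point of $\mathcal B_\tau$ is $\mathbb R^4_\tau$. In particular, $[M_\tau]$ has dimension zero.*
3. *A cyclic group of odd order has at most one linear type.*

*Proof.* Let $v(1)=0$, and for $g\neq1$ let $v(g)$ be half the left side of (3) minus half the right side. Lemma 2.3 gives $i(\operatorname{Hom}(J,E))=\langle v,J\rangle$. Since $\sum_J\langle v,J\rangle\dim J=v(1)=0$, one of these integers is positive unless $v=0$. This proves the first assertion.

For the second, rescale the two matrices of $g$ by a common scalar to lie in $SU(2)$, and let $x_\pm$ be their traces. The complexified adjoint bundle on $\widehat X$ has charge $4$ and limiting characters $x_\pm^2-1$. Its index character is $5$ at the identity. At $g\ne1$, identity (3) gives
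$$\tfrac12\big((s(g)-1)(x_+^2-1)-(s(g)+1)(x_-^2-1)\big)=x_+x_-+1.$$
This is the character of $\mathbb R^4_\tau\oplus\mathbb R$. The position equation removes the last summand, and $\mathbb R^4_\tau$ has no invariants.

Finally, for a cyclic group of odd order, normalize determinants to be trivial. Write the weights of $V_-$ and $V_+$ as $\pm a$ and $\pm b$. If $(V_-',V_+')$ is another linear type, (3) gives $V_+\otimes V_-'\cong V_-\otimes V_+'$. After changing signs, we have
$$b+a'=a+b',\qquad b-a'=\pm(a-b').$$
The plus sign gives $a=b$, contrary to Lemma 3.1. The minus sign gives $b=b'$ and $a=a'$. ∎

For a linear type, we write $c(\tau)$ for the count of $[M_\tau]$.

### 3.2. Adding a flat summand

By the *characteristic numbers* of $\tau$, we mean the pairings of $[M_\tau]$ with polynomials in the characteristic classes of the index bundles $\operatorname{Ind}(\operatorname{ad}E\otimes S)$. With integral coefficients, $S$ ranges over complex representations of $H$ and we use Chern classes. Modulo $2$, it ranges over real representations and we use Stiefel–Whitney classes. In our applications of Lemma 2.8, the contribution of $\tau$ is a linear combination of these numbers.

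**Proposition 3.4.** *If $|H|>2$ and $\tau$ is not linear, then all its characteristic numbers vanish.*

*Proof.* Choose $J$ as in Lemma 3.3, and set $n=i(\operatorname{Hom}(J,E))>0$. Consider instantons of position zero on $E'=E\oplus J$. They form a compact set by Corollary 2.5.

Since $1/|H|$ is the least positive charge, a reducible solution has a flat summand. This summand occurs in both $V_-\oplus J$ and $V_+\oplus J$, so it equals $J$ by Lemma 3.1. Thus the reducible solutions are exactly the sums of $J$ with solutions of type $\tau$. Their stabilizer is $U(1)$, acting with weight one on $\operatorname{Hom}(J,E)$. The flat summands of their adjoint bundle have $H^1=H^2=0$, so their virtual class is $[M_\tau]$. All other solutions have trivial stabilizer, and the link bounds. By Lemma 2.7, it remains to extend the characteristic classes and a suitable class $u$ over the irreducible configuration space of $E'$.

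Choose an end at which $J$ does not occur in the limit of $E$. The multiplicity space of $J$ in the corresponding limit of $E'$ is a gauge-equivariant line bundle $\mathcal L$. The center acts trivially on
$$\operatorname{Ind}(\mathfrak u(E')\otimes S)-\operatorname{Ind}\big(\operatorname{Hom}(J\otimes\mathcal L,E')_{\mathbb R}\otimes S\big).$$
On the reducible locus, the two copies of $\operatorname{Hom}(J\otimes\mathcal L,E)$ cancel. What remains is $\operatorname{Ind}(\operatorname{ad}E\otimes S)$, up to a trivial bundle. This extends the characteristic classes.

Some irreducible representation $J'$ has multiplicity one in $V_-$ or $V_+$. Otherwise both would be scalar, and Lemma 3.1 would embed $H$ in $\{\pm1\}$. Take the determinant of the multiplicity space of $J'$ in that limit of $E'$, and tensor it with the power of $\mathcal L$ that makes scalars act trivially. The stabilizer of a reducible acts on this line with weight one. Its first Chern class is the required $u$. ∎

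### 3.3. The collar

We use the collar theorem of Donaldson and Taubes in the following form.

**Theorem 3.5** ([Don83], [Tau87, Sections 9–10]). *The sufficiently concentrated instantons in $\mathcal B$ are regular. For some $\lambda_0>0$, center and scale identify an open set of them with $\widehat X\times(0,\lambda_0)$, equivariantly for $G\times\langle t\rangle$. For $0<\lambda<\lambda_0$, the complement of $\widehat X\times(0,\lambda)$ in the moduli space is compact modulo $\langle t\rangle$.*

Our ends are admissible in the sense of [Tau87], since $\widehat X/\langle t\rangle$ is homeomorphic to $S^1\times S^3$. That paper is written for one end, but the number of ends does not enter this argument. The gluing takes place in a ball; see [DK90, Sections 7.2, 7.3 and 8.2]. From the rest of the manifold it requires that $H^1=H^2=0$ at the trivial connection, and that a concentrating sequence converge to this connection in the weighted norm away from the ball. Lemmas 2.2 and 2.4 supply both facts. Equivariance holds because center and scale are defined from the curvature density.

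**Proposition 3.6.** *Every subgroup $C_p\le G$ of odd prime order has a linear type $\tau$ with $c(\tau)\ne0$.*

*Proof.* On the collar, $\zeta$ differs by a bounded amount from the value of $f$ at the center. Modify $\zeta$ invariantly near the collar so that they agree for small scales. Outside a compact set, the zeros of $(F^+,\zeta)$ are then regular and form $Y\times(0,\lambda)$. The action there is free.

The class $[Y/C_p]$ is nonzero in $\Omega_3(BC_p)\cong H_3(C_p)$, so it is represented by a lens space. Hence $Y$ bounds a compact oriented $C_p$-manifold $Q$ with exactly one fixed point. Along the collar, a finite-dimensional model is the product of the zero set with a ball in $F$. Truncate it and attach the product of $Q$ with this ball. We obtain an oriented model of index $4$ with compact zero set.

In Lemma 2.8, the fixed point of $Q$ contributes a nonzero term, and the total is zero. Some type therefore has a nonzero characteristic number. It is linear by Proposition 3.4. Its virtual class has dimension zero, so its count is nonzero. ∎

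## 4. A quadratic relation from $Sp(2)$ instantons

Throughout this section, $H=C_p$ with $p$ an odd prime, $\tau=(V_-,V_+)$ is a linear type, and $c=c(\tau)$. We normalize $V_\pm$ to be $Sp(1)$ representations, with weights $\pm a$ and $\pm b$ as before. We first construct a cobordism and then count its boundary.

**Theorem 4.1.** *We have $c^2=\pm c$.*

For the round cylinder, the cobordism parametrizes sums of two translates of the standard instanton. At one end they coincide, and at the other they are far apart. In general, these ends will contribute $c/2$ and $c^2/2$, up to sign.

### 4.1. The cobordism

Consider the $Sp(2)$ bundle on $N_H$ with limits $V_\pm\oplus V_\pm$ and charge $2/p$. At $E\oplus E$, its adjoint bundle is $\mathbb R\oplus(\operatorname{ad}E)^{\oplus3}$. Its index is therefore $-1+3=2$. For a large integer $T$, let $\mathcal Z_T$ be the problem of index zero given by
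$$F_A^+=0,\qquad\zeta_{1/4}(A)=0,\qquad\zeta_{3/4}(A)=T.$$

**Lemma 4.2.** *For large $T$, the rational count of $\mathcal Z_T$ is $\pm c/2$.*

*Proof.* Replace the last equation by $\zeta_{3/4}\le T$. In a sequence breaking into two pieces, $\zeta_{1/4}$ and $\zeta_{3/4}$ approach the positions of the pieces. Hence the zero set is compact by Corollary 2.5.

A solution with infinite stabilizer either splits off a complex line bundle or has the form $E\oplus E^*$ for a $U(2)$ instanton $E$. The first case is excluded by Lemma 3.1. In the second, the weight of $\det E$ belongs to both $\{0,\pm2a\}$ and $\{0,\pm2b\}$. Since $a\ne\pm b$, it is zero, and $E$ has type $\tau$.

These solutions have bounded $\zeta_{3/4}$, and their virtual count is $c$. Their stabilizer is $O(2)/\{\pm1\}$. Its identity component acts with weight one on the normal summand $\operatorname{ad}E\otimes\mathbb C$, whose complex index is one. Orienting this circle gives a double cover of a neighborhood of the stratum, to which Lemma 2.7 applies. The link therefore counts $\pm c/2$, and it is cobordant to $\mathcal Z_T$. ∎

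### 4.2. The pieces of charge $1/p$

For a representation $U\colon H\to Sp(2)$, let $\mathcal P_1(U)$ be the configuration space of charge $1/p$ from $V_-\oplus V_-$ to $U$. Let $\mathcal P_2(U)$ be that from $U$ to $V_+\oplus V_+$. Denote their indices by $i_1$ and $i_2$, and put $U_0=V_+\oplus V_-$. The words *diagonal* and *off-diagonal* refer to the splitting
$$\mathfrak{sp}(2)=\big(\mathfrak{sp}(1)\oplus\mathfrak{sp}(1)\big)\oplus\mathbb H.$$

**Lemma 4.3.** *If $U\not\cong U_0$, all instantons in $\mathcal P_1(U)$ and $\mathcal P_2(U)$ have trivial stabilizer, and $\min(i_1,i_2)\le0$.*

*If $U=U_0$, the reducible instantons are $E\oplus V_-$ and $V_+\oplus E$, respectively, with $E$ of type $\tau$. Their off-diagonal index is zero, and $i_1,i_2\le0$.*

*Proof.* A connection with nontrivial stabilizer reduces to $U(2)$ or $Sp(1)\times Sp(1)$. The first reduction would make its charge an even multiple of $1/p$. In the second, one factor is flat.

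For $\mathcal P_1(U)$, the other factor has charge $1/p$ and runs from $V_-$ to a representation with weights $\pm b'$. By (1), we have $b'^2\equiv b^2\pmod p$. Since $p$ is prime, this representation is $V_+$. The argument for $\mathcal P_2(U)$ is the same.

Lemma 2.3 gives $i_1+i_2+h(U)=2$, where $h$ denotes the dimension of the centralizer. Since $h(U)\ge2$, one index is nonpositive.

The off-diagonal bundle of $E\oplus V_-$ is the underlying real bundle of a twist of $E$ by a character. Its index vanishes by (3). Hence $i_1=1-h(V_-)\le0$, and similarly for $i_2$. ∎

We next choose perturbations that can be applied to two distant pieces at once. Put $D=X[-2R,2R]$ and $D'=X[-R,R]$. Define $\zeta^D$ in the same way as $\zeta$, integrating only over $D$. Choose $R\ge2m$ so large that every instanton in the finitely many spaces $\mathcal P_j(U)$ with $|\zeta|\le2$ satisfies the following:

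- **(a)** its energy outside $D'$ is less than $\epsilon/4$, and $|\zeta^D-\zeta|<1/2$;
- **(b)** its $H^2$ is spanned by smooth forms supported in $D'$;
- **(c)** if it is reducible, the off-diagonal part of its $H^1$ injects into $\Omega^1(D)/d_A\Omega^0(D)$.

At each instanton, these conditions hold for large $R$ and persist nearby, so compactness gives a uniform choice. For (c), note that a form exact on every compact set has a unique global primitive, which lies in $\widehat L^2_{4,\delta}$ by the Poincaré inequality.

Let $O_j$ be a small neighborhood, among gauge classes of $L^2_3$ connections on $D$, of the restrictions of the instantons in $\bigsqcup_U\mathcal P_j(U)$ with $|\zeta|\le1$. We take it so small that an instanton restricting to its closure has $|\zeta|\le2$. We consider only zeros whose restrictions lie in $O_j$.

A *local perturbation* of $(F^+,\zeta^D)$ is a smooth gauge-equivariant function of $A|_D$, whose values are a self-dual form supported in $D'$ and a real number. We construct these in Coulomb slices on $D$, from cutoff functions and finitely many smooth forms. They gain a derivative, so elliptic bootstrapping applies to the perturbed equations.

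By (a), (b) and Sard's theorem, the equations of type $\tau$ have an arbitrarily small local perturbation $\mu$ whose zeros $E_1,\dots,E_n$ are regular. Their signs sum to $c$.

**Lemma 4.4.** *There are arbitrarily small local perturbations $\mu,\nu_1,\nu_2$ with the following properties.*

1. *For $U\not\cong U_0$, one of the two perturbed problems on $\mathcal P_j(U)$ has no zeros.*
2. *For $U=U_0$, the zeros are exactly $E_i\oplus V_-$ and $V_+\oplus E_i$. Their off-diagonal complexes are exact.*
3. *On diagonal connections near these zeros, $\nu_1=\mu\oplus0$ and $\nu_2=0\oplus\mu$.*

*Proof.* For $U\not\cong U_0$, one problem has trivial stabilizers and negative index once the position equation is imposed. Its solutions remain irreducible on $D$ by unique continuation [DK90, Section 4.3.4]. Thus (b) and Sard's theorem remove its zeros.

Consider $\mathcal P_1(U_0)$. A connection on $D$ near some $E\oplus V_-$ is gauge equivalent to $B+\alpha$, where $B=B'\oplus B''$ is diagonal and $\alpha$ is off-diagonal and orthogonal to the image of $d_B$. This form is unique up to diagonal gauge transformations. Both statements follow from the implicit function theorem, since there are no off-diagonal parallel sections. Set
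$$\nu_1(B+\alpha)=\big(\mu(B')\oplus0\big)+\kappa_B(\alpha),$$
where $\kappa_B$ is linear with off-diagonal values, and cut off outside this neighborhood. For small perturbations, the reducible zeros are the $E_i\oplus V_-$.

First take $\kappa=0$. At each reducible zero, the off-diagonal complex has $H^0=0$ and index zero. The centralizer of $V_-$ is $U(1)$ or $Sp(1)$ and acts by scalars, so $H^1$ and $H^2$ are isomorphic representations of it. Conditions (b) and (c) persist for small $\mu$. We can therefore choose a small equivariant finite rank operator $\kappa$ inducing an isomorphism $H^1\to H^2$, and extend it in a slice. This makes the complex exact.

The reducible zeros are now isolated, and the others form a compact set of irreducible connections. These are anti-self-dual outside $D'$. By the choice of $m$, the fundamental group of each component of $N_H\smallsetminus D'$ is generated by loops in $D$. Unique continuation thus shows again that their restrictions to $D$ are irreducible. Their index is negative, so a further small perturbation, supported away from the reducibles, removes them. The construction of $\nu_2$ is symmetric. ∎

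### 4.3. Counting separated instantons

**Lemma 4.5.** *For large $T$, the rational count of $\mathcal Z_T$ is $\pm c^2/2$.*

*Proof. Step 1: deforming the equations.* Let $\mathcal O_T$ consist of connections whose restrictions to $D$ and $t^TD$ lie in $O_1$ and the translate of $O_2$. By Corollary 2.5, it contains all zeros of $\mathcal Z_T$ for large $T$.

Stabilizers in $\mathcal O_T$ are finite. Indeed, restriction to $D$ shows that a circle of symmetries would split off a line bundle. Its first Chern class would give a common summand of $V_-$ and $V_+$.

On $\mathcal O_T$, first deform $(\zeta_{1/4},\zeta_{3/4}-T)$ linearly to the two local positions. Then turn on $\nu_1$ and the translate of $\nu_2$.

Throughout this homotopy, a zero is anti-self-dual outside $D'\cup t^TD'$. Its energy there is less than $\epsilon$, by (a), the smallness of $O_j$ and the Chern–Weil formula. Lemma 2.4 applies on this complement, and elliptic bootstrapping applies on the two compact pieces. Thus the zeros in the closure of $\mathcal O_T$ form a compact set. As $T\to\infty$, they subconverge to pairs of zeros on $\mathcal P_1(U)$ and $\mathcal P_2(U)$, for a common $U$.

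During the first deformation, these limits have $|\zeta|<1/2$ by (a), so they avoid $\partial O_j$. By compactness, the same holds during the second deformation if the perturbations are small enough. Hence no zero reaches $\partial\mathcal O_T$ for large $T$, and the count is unchanged.

*Step 2: all zeros are diagonal.* Use Sobolev norms with weight $1$ on $X[0,T]$, growing at exponential rate $\delta$ outside it. Their multiplication constants are independent of $T$.

By Lemma 4.4, a sequence of zeros of the final equations subconverges to a pair $(E_i\oplus V_-,V_+\oplus E_j)$. The centralizer of $U_0$ is diagonal, by Lemma 3.1. The gauges of Lemma 2.4 therefore express these zeros as $B+\alpha$, where $B$ is diagonal and within $o(1)$ of $E_i\oplus t^TE_j$, and $\alpha$ is off-diagonal with $\|\alpha\|=o(1)$.

Let $L_B$ be the off-diagonal linearization of the perturbed equation. The off-diagonal representation at $U_0$ has no invariants. Its periodic complex is thus exact for all sufficiently small weights, including zero.Consequently, the off-diagonal complexes of the two pieces remain exact with weight zero on their inner ends. Let $(P_1^0,P_1^1)$ and $(P_2^0,P_2^1)$ be bounded contracting homotopies. Choose cutoffs on the neck with $\beta_1^2+\beta_2^2=1$ and derivatives $O(1/T)$, and set
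$$P^r=\beta_1P_1^r\beta_1+\beta_2P_2^r\beta_2.$$
The commutators with the cutoffs and the differences of coefficients tend to zero. Hence
$$P^0d_B=1+o(1),\qquad d_BP^0+P^1L_B=1+o(1),\qquad L_BP^1=1+o(1)\tag{4}$$
in operator norm.

By equivariance, the off-diagonal part of the equation vanishes on diagonal connections. At our zero it therefore gives $\|L_B\alpha\|\le C\|\alpha\|^2$. By (4),
$$\|\alpha-d_BP^0\alpha\|=o(1)\|\alpha\|.$$
Apply the gauge transformation whose linear term subtracts $d_BP^0\alpha$. For large $T$, this at least halves the off-diagonal norm and changes $B$ by $O(\|\alpha\|^2)$. The estimates persist under iteration, and the gauge transformations converge. Thus the zero is diagonal in a nearby gauge.

*Step 3: the count.* Near each pair, the perturbed curvature equations for the two diagonal factors decouple exactly, by Lemma 4.4(3). Their solutions form a product of two regular curves. On this product, the position equations converge in $C^1$ to those of the separate factors.

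There is therefore exactly one zero for each ordered pair $(E_i,E_j)$. It is regular by (4). Its factors are irreducible and have different positions, so its stabilizer has order two.

It remains to compare signs. Over $\mathcal B_\tau\times\mathcal B_\tau$, the $Sp(2)$ determinant line is the product of those of the two factors and that of the off-diagonal operator. Join the finitely many $E_i$ by paths in $\mathcal B_\tau$. Over the product of these compact sets, linear gluing identifies the off-diagonal line with the product of the off-diagonal lines of the two pieces; compare [Don02, Section 5.4]. Where the operators are invertible, this identification respects their canonical orientations.

The off-diagonal operator on each piece commutes with a circle in the centralizer of the flat factor, so it is complex linear. Its canonical orientation at an invertible point is therefore its complex orientation. It follows that the sign of the zero indexed by $(i,j)$ is the product of the signs of $E_i$ and $E_j$, up to a sign independent of $(i,j)$. The sum is $\pm c^2/2$. ∎

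*Proof of Theorem 4.1.* Compare Lemmas 4.2 and 4.5. ∎

**Corollary 4.6.** *Every subgroup of odd prime order has exactly one linear type, and its count is $\pm1$.*

*Proof.* Combine Lemma 3.3, Proposition 3.6 and Theorem 4.1. ∎

## 5. Applications to the space form problem

We use Corollary 4.6 to produce linear types for larger subgroups, and then compare these with Milnor's list.

**Proposition 5.1.** *Let $p$ be an odd prime. A subgroup of $G$ has a linear type if it is of either of the following forms:*

1. *$C_p\rtimes P$, where $P$ is a $2$-group;*
2. *$C_p\times C_q$, where $q\ne p$ is an odd prime.*

*Proof.* In the first case, choose a chain from $C_p$ to $C_p\rtimes P$ in which each subgroup has index two in the next. For $H$ in this chain, let $c(H)\in\mathbb F_2$ be the sum of the counts of its finitely many linear types. We have $c(C_p)=1$ by Corollary 4.6.

Let $H<H'$ be consecutive. The group $H'/H$ acts on the union of the $\mathcal B_\tau$ over the linear types of $H$. Its fixed components correspond to those types of $H'$ that restrict to linear types. In Lemma 2.8, the nonlinear ones contribute zero by Proposition 3.4. For a linear one, Lemmas 3.1 and 3.3 show that both the fixed index and the normal index vanish, so it contributes its count. Hence $c(H')=c(H)$. By induction, $c(C_p\rtimes P)=1$.

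In the second case, $C_q$ acts on the problem associated with the linear type of $C_p$. Its count is nonzero modulo $q$. By Lemma 2.8, some type of $C_p\times C_q$ has a nonzero characteristic number. Proposition 3.4 shows that this type is linear. ∎

We need the following form of Milnor's classification.

**Lemma 5.2.** *Let $G$ have cohomological period dividing four, and suppose that it has no free orthogonal action on $S^3$. Then $G$ contains one of the following:*

1. *a group $C_p\rtimes P$, with $p$ an odd prime and $P$ a $2$-group, that has no free orthogonal action on $S^3$;*
2. *a group $(C_p\times C_q)\rtimes Q_8$, with $p,q$ distinct odd primes and $Q_8=\langle x,y\rangle$, where $x$ inverts both factors, while $y$ centralizes $C_p$ and inverts $C_q$.*

*Proof.* Periodicity excludes $C_2\times C_2$. Two distinct involutions would therefore generate a group containing a dihedral group of order $2p$, which is of the first kind.

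If there is at most one involution, [Mil57, Theorems 2 and 3] shows that $G$ is the product of a cyclic group of coprime order with one of the following groups, none of which has a free orthogonal action on $S^3$:

- $Q(8n,k,l)$, with $n$ odd and $n>k>l\ge1$;
- $Q(8n,k,l)$, with $n$ even and $k>l\ge1$;
- $P''_{48r}$, with $r\ge3$ odd.

In the first family, primes $p\mid n$ and $q\mid k$ give a subgroup of the second kind. In the other two, take $p\mid k$ or $p\mid r$, respectively. The normal subgroup $C_p$ and a Sylow $2$-subgroup generate $Q(2^j,p,1)$ with $j\ge4$. This is of the first kind. ∎

We can now prove the results of the introduction, beginning with the main theorem.

**Theorem 1.1.** *Let $G$ be a finite group. There is a closed orientable smooth 4-manifold with Euler characteristic zero and fundamental group of the form $G\rtimes\mathbb Z$ if and only if $G$ acts freely and orthogonally on $S^3$.*

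*Proof.* A free orthogonal action gives the manifold $S^1\times(S^3/G)$. Conversely, suppose that $X$ exists. By Proposition 5.1 and Lemma 3.1, the group $G$ has no subgroup of the first kind in Lemma 5.2. Suppose that it has one of the second kind.

By Proposition 5.1, the group $C_{pq}=C_p\times C_q$ has a linear type, say with weights $\pm a$ and $\pm b$. This type is unique by Lemma 3.3, so it is invariant under conjugation by $y$. Conjugation multiplies weights by $1$ modulo $p$ and by $-1$ modulo $q$. Hence each of $a,b$ is divisible by $p$ or $q$. By Lemma 3.1, they are not divisible by the same prime.

From now on we use only the element $x$, so we may interchange $p$ and $q$. Thus we may assume that $V_+$ is nonscalar on $C_p$ and that $V_-$ is nonscalar on $C_q$.

Choose a linear type $(V'_-,V'_+)$ for $C_p\rtimes\langle x\rangle$, using Proposition 5.1. Its restriction is the unique linear type of $C_p$, so $V'_+$ is nonscalar on $C_p$. Since $x$ inverts $C_p$, it does not act as a scalar on $V'_+$.

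Rescale the two matrices of $x$ to elements $x_\pm\in SU(2)$. The involution $x^2$ acts freely on $S^3$, and is therefore the antipodal map. It follows that $\{x_+^2,x_-^2\}=\{1,-1\}$. As $x_+$ is not central, it has trace zero, and $x_-=\pm1$. Equation (3) now gives $s(x)=-1$.

Apply the same argument to $C_q\rtimes\langle x\rangle$. This time $x_-$ has trace zero and $x_+=\pm1$, so (3) gives $s(x)=1$. This is a contradiction, and the theorem follows from Lemma 5.2. ∎

*Proof of Corollary 1.2.* By [Mad83, DM85], there is a group $G=Q(8p,q,1)$ that acts freely, preserving orientation, on an integral homology 3-sphere $\Sigma$. The homomorphism
$$\pi_1(S^1\times\Sigma/G)\longrightarrow\mathbb Z\times G$$
is onto and has perfect kernel.

The target is virtually cyclic, and hence is good in the sense of Freedman. The plus construction of [FQ90, Section 11.1] therefore gives a closed orientable topological 4-manifold with this fundamental group and the homology of $S^1\times\Sigma/G$. Its Euler characteristic is zero, so its universal cover is $S^3\times\mathbb R$. This gives the topological action.

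A smooth action as in the statement would have a closed orientable smooth quotient with Euler characteristic zero. Since $G$ has no free orthogonal action on $S^3$, this contradicts Theorem 1.1. ∎

*Proof of Corollary 1.3.* A closed 3-manifold with finite fundamental group is orientable. Apply Theorem 1.1 to its product with $S^1$. ∎
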